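\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fG}{\mathfrak G}
\newcommand{\bF}{\mathbf F}
\newcommand{\bT}{\mathbf T}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\om}{\omega}
\newcommand{\lc}{\lesssim}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1.}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Endpoint $L^p$ regularity of averages over curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

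\begin{abstract}
We prove that averages over a nondegenerate curve in $\R^d$, $d\ge3$, map $L^p$ to $L^p_{1/p}$ at the critical exponent $p=2d-2$. For the helix this is the $L^4\to L^4_{1/4}$ bound. We then determine all $L^p\to L^p_\alpha$ estimates, $1<p<\infty$, for curves of finite type, including every endpoint. The proofs rest on a decoupling inequality for cones which has no $\eps$-loss.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Fix $d\ge3$, a compact interval $I_0$ and a curve $\gamma:I_0\to\R^d$. The \emph{type} of $\gamma$ at $s$ is the least $m$ for which $\gamma'(s),\dots,\gamma^{(m)}(s)$ span $\R^d$, and the \emph{maximal type} $n$ is the largest of these numbers. The curve is \emph{nondegenerate} if $n=d$; in $\R^3$ this means that curvature and torsion do not vanish. Given a real function $\chi$ of bounded variation, put
\[
\cA f(x)=\int_{I_0}f(x-\gamma(s))\chi(s)\,ds .
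\]
We ask for which $p$ and $\alpha$ this operator maps $L^p(\R^d)$ to the Sobolev space $L^p_\alpha(\R^d)$. By duality it is enough to consider $p\ge2$. The relevant order of smoothing is
\[
\alpha_d(p)=\min\Big\{\frac1p,\ \frac1d\Big(\frac12+\frac1p\Big)\Big\},
\]
and the two expressions in the minimum agree at $p=2d-2$.

For the helix, Oberlin and Smith \cite{OS} showed that the $L^p\to L^p_{1/p}$ bound fails when $p<4$, and Oberlin, Smith and Sogge \cite{OSS} improved on the estimates which follow from Fourier decay alone. Pramanik and Seeger \cite[Theorem 1.1]{PS} proved the $L^p\to L^p_{1/p}$ bound for $C^{n+5}$ curves in $\R^3$ when $p>\max\{n,(p_W+2)/2\}$. Here $p_W$ is the exponent in Wolff's inequality for the light cone \cite{W}. Bourgain and Demeter \cite{BD} later showed that $p_W=6$, which gives the range $p>\max\{n,4\}$.

Beltran, Guo, Hickman and Seeger \cite{BGHS1} obtained the bound for nondegenerate curves in $\R^4$ when $p>6$, and showed that $\alpha\le\alpha_d(p)$ is necessary in every dimension. Ko, Lee and Oh \cite{KLO2} proved it for all $d$ and $p>2d-2$. For $2<p\le2d-2$ these results give only $\alpha<\alpha_d(p)$. Both \cite[\S3.1]{BGHS1} and \cite[\S1]{KLO2} single out the case $\alpha=\alpha_d(p)$ as an open problem. Our first theorem settles it.

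\begin{thm}\label{main}
Let $\gamma\in C^d(I_0)$ be nondegenerate and $2\le p<\infty$. Then $\cA$ maps $L^p$ boundedly to $L^p_{\alpha_d(p)}$. In particular $\cA:L^p\to L^p_{1/p}$ is bounded for $p=2d-2$.
\end{thm}

For curves of finite type we obtain a complete answer.

\begin{thm}\label{finite}
Let $\gamma\in C^n(I_0)$ have maximal type $n$, and let $2\le p<\infty$. Then $\cA$ maps $L^p$ boundedly to $L^p_\alpha$ provided that

(i) $\alpha\le\min\{\alpha_d(p),1/n\}$, and

(ii) if $n>d$, the equalities $\alpha=\alpha_d(p)=1/n$ do not both hold.

\noindent Conversely, (i) and (ii) are necessary if $\gamma$ is injective and $\chi$ is continuous and nonzero at an interior point of type $n$.
\end{thm}

In $\R^3$, therefore, the $L^p\to L^p_{1/p}$ bound of \cite{PS} holds precisely when $p\ge4$ and $p>n$. For smooth curves with $n\ge2d-2$, Theorem \ref{finite} is known from \cite[Corollary 1.2]{KLO2} and \cite{BGHS1}; the failure at $p=n$ goes back to an example of Christ \cite{Ch}. When $d\le n<2d-2$, the new estimates are those with
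\[
\alpha=\alpha_d(p),\qquad \frac{2n}{2d-n}<p\le2d-2 .
\]
For $d<n<2d-2$ the failure at $p=2n/(2d-n)$ also appears to be new.

\medskip

\noindent{\it Remark.} The other problem treated in \cite{PS} is the boundedness of the maximal operator generated by dilates of $\gamma$. For smooth nondegenerate curves the optimal range $p>d$ is now known \cite{KLO1,BGHS2,GMO,GOS}, and we do not consider that operator here.

\medskip

There are two obstacles at $p=2d-2$. The first is the $\eps$-loss in the decoupling theorems. We remove it for exponents near $2d-2$. In the simplest case, if the $\widehat{F_\theta}$ are supported in the usual $1\times\delta\times\delta^2$ plates along the light cone in $\R^3$, we show that
\[
\Big\|\sum_\theta F_\theta\Big\|_4\le C\delta^{-1/4}\Big(\sum_\theta\|F_\theta\|_4^4\Big)^{1/4}.
\]
The proof uses no earlier decoupling theorem. It combines three known ideas: the biorthogonality of Fefferman and C\'ordoba \cite{F,Co}, in the form for curves found in \cite{GGPRY}; the approximation of a short cone by a cylinder \cite{BD,GWZ}; and the separation of high and low frequencies of a square function \cite{GWZ,GMW}. For the parabola, loss-free $\ell^2$ decoupling for $p<6$ is the subject of the recent preprint \cite{Par}. The usual passage from the parabola to the cone, however, loses a constant at each of an unbounded number of steps.

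The second obstacle is that all dyadic frequencies, and all dyadic distances to the cone of slowest Fourier decay, contribute equally. We sort these contributions by a spatial scale $r$. Those with a given $r$ add up to a function which, roughly speaking, is evenly spread over cubes of side $r$ but occupies only a small part of much larger cubes. Different values of $r$ then interact weakly and can be summed in $\ell^p$.

\medskip

{\it Structure of the paper.} The decoupling inequality is proved in \S\ref{dec}, and Theorem \ref{main} in \S\ref{reg}. The positive part of Theorem \ref{finite} is deduced in \S\ref{ft}, and \S\ref{nec} contains the counterexamples.

\section{A variant of Wolff's inequality without loss}\label{dec}

We begin with notation. The \emph{spectrum} of a function is the support of its Fourier transform. The scales $\delta,\sigma,\mu,\rho,r,R,K$ are integer powers of $2$. We write $\cD_\sigma$ for the set of dyadic subintervals of $[0,1]$ of length $\sigma$, and $s_J$ for the left endpoint of $J$. Put
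\[
\phi_j(s,\xi)=\inn{\gamma^{(j)}(s)}{\xi}.
\]

Let $\zeta$ be smooth, even, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $P_{\le\mu}$ have multiplier $\zeta(|\xi|/\mu)$, and let $P_\mu=P_{\le\mu}-P_{\le\mu/2}$. Fix a Schwartz function $\psi$ with spectrum in $\{|\xi|\le1/4\}$ and $|\psi|\ge1$ on $[-1,1]^d$. For a cube $Q$ with center $x_Q$ and side $t$, let $\psi_Q(x)=\psi((x-x_Q)/t)$.

The function $w=|\psi|^2*(1+|\cdot|)^{-4d}$ is comparable to $(1+|x|)^{-4d}$ and has spectrum in $\{|\xi|\le1/2\}$. With $w_t=t^{-d}w(\cdot/t)$, Plancherel's theorem gives
\begin{equation}\label{orth}
\Big|\sum_iG_i\Big|^2*w_t\lc\sum_i|G_i|^2*w_t
\end{equation}
whenever the $1/t$-neighborhoods of the spectra of the $G_i$ have bounded overlap.

A family $\fG$ of $C^d$ curves on $[0,1]$ is \emph{admissible} if the derivatives of orders $1,\dots,d$ are uniformly bounded and equicontinuous, and $|\det(\gamma',\dots,\gamma^{(d)})|$ is bounded away from zero. For a dyadic interval $J$ let $\cL_J$ be the matrix with columns $|J|^j\gamma^{(j)}(s_J)$, and define the rescaled curve
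\[
\gamma_J(t)=\cL_J^{-1}\big(\gamma(s_J+|J|t)-\gamma(s_J)\big).
\]
Then
\begin{equation}\label{resc}
\inn{\gamma_J^{(j)}(t)}{\cL_J^T\xi}=|J|^j\phi_j(s_J+|J|t,\xi).
\end{equation}
We have $\gamma_J^{(j)}(0)=e_j$ and $\|\cL_J^{-1}\|\lc|J|^{-d}$. Hence the rescaled curves again form an admissible family, and as $|J|\to0$ they converge in $C^d$, uniformly, to $\gamma_\circ(t)=(t,t^2/2,\dots,t^d/d!)$. A composition of rescalings is a rescaling, so we may assume that $\fG$ is closed under this operation. In this section and the next, constants depend on $\gamma\in\fG$ only through $\fG$.

\begin{lemma}\label{high}
Let $\sigma\le\eps\le1$ and $2\le q\le d$. For $\tau\in\cD_\sigma$ let $g_\tau$ have spectrum in $\{\eta:\mu/2\le|\eta|\le2\mu,\ |\phi_1(s_\tau,\eta)|\le C\eps\mu\}$. Then
\[
\Big\|\sum_\tau g_\tau\Big\|_q\lc\eps^{1/d^2}\sigma^{\frac1q-1}\Big(\sum_\tau\|g_\tau\|_q^q\Big)^{1/q}.
\]
\end{lemma}

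\begin{proof}
Choose bump functions $b_\tau$ with uniformly integrable kernels which equal $1$ on these sets and are supported where $|\eta|\approx\mu$ and $|\phi_1(s_\tau,\eta)|\lc\eps\mu$. If $b_\tau(\eta)\ne0$, then $\tau\subset\{s:|\phi_1(s,\eta)|\lc\eps|\eta|\}$. Split $[0,1]$ into $O(1)$ intervals, on each of which $|\phi_j(s,\eta)|\gtrsim|\eta|$ for some $j\le d$. By van der Corput's sublevel set estimate, the last set has measure $O(\eps^{1/(d-1)})$. So the supports of the $b_\tau$ overlap $O(\sigma^{-1}\eps^{1/(d-1)})$ times.

The map $(g_\tau)\mapsto\sum b_\tau(D)g_\tau$ therefore has norm $O((\sigma^{-1}\eps^{1/(d-1)})^{1/2})$ from $\ell^2(L^2)$ to $L^2$. Its norm from $\ell^\infty(L^\infty)$ to $L^\infty$ is $O(\sigma^{-1})$, and we interpolate.
\end{proof}

Fix an integer $3\le L\le d$ and $B\ge1$. A \emph{$\delta$-family} for $\gamma$ is a collection $(F_\theta)_{\theta\in\cD_\delta}$ in which $F_\theta$ has spectrum in the plate
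\begin{equation}\label{plate}
\big\{\xi:\ |\phi_j(s_\theta,\xi)|\le B\delta^{(L-j)_+}\ \ (1\le j\le d),\quad|\phi_L(s_\theta,\xi)|\ge1/B\big\}.
\end{equation}
It is \emph{separated} if $|\phi_L(s,\xi)|\ge1/(2B)$ for all $s\in[0,1]$ and all $\xi$ in these spectra. We write $F=\sum_\theta F_\theta$ and $F_\tau=\sum_{\theta\subset\tau}F_\theta$.

\begin{proposition}\label{decoupling}
There are $u_0>2L-2$ and $c>0$ with the following property. Let $2L-2\le v\le u\le u_0$ and $\vt=1/v-1/u$. Then every $\delta$-family satisfies
\begin{equation}\label{dec1}
\|F\|_u\lc E:=\delta^{d(L-1)\vt}\,\delta^{\frac1v-\frac12}\Big(\sum_\theta\|F_\theta\|_v^v\Big)^{1/v}.
\end{equation}
If the family is separated, then also
\begin{equation}\label{dec2}
\big\|P_\mu(|F|^2)\big\|_{u/2}\lc\min\{1,\ \mu+\delta^{L-1}/\mu\}^c\,E^2 .
\end{equation}
\end{proposition}

\begin{proof}
We take $u_0\le2d$ so close to $2L-2$ that $\vt\le1/(4d^4)$. The implicit constants in Steps 1--3 are uniform in $u$ and $v$.

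\step{1} Let $\delta\le\sigma\le1$ and $\tau\in\cD_\sigma$. By \eqref{resc}, the functions $F_\theta(\sigma^{-L}\cL_\tau\,\cdot)$, $\theta\subset\tau$, form a $(\delta/\sigma)$-family for $\gamma_\tau$ with the same $B$. Suppose that \eqref{dec1} holds with constant $\fC$ for all these rescaled families. Since $|\det(\sigma^{-L}\cL_\tau)|\approx\sigma^{d(d+1)/2-dL}$, we get
\[
\|F_\tau\|_u\lc\fC\,\sigma^{-d(d-1)\vt/2}\,\delta^{d(L-1)\vt}(\delta/\sigma)^{\frac1v-\frac12}\Big(\sum_{\theta\subset\tau}\|F_\theta\|_v^v\Big)^{1/v}.
\]
As $\ell^v\subset\ell^u$, it follows that
\begin{equation}\label{coarse}
\sigma^{\frac1u-\frac12}\Big(\sum_{\tau\in\cD_\sigma}\|F_\tau\|_u^u\Big)^{1/u}\lc\fC\,\sigma^{-d^2\vt}E .
\end{equation}

\step{2} Suppose in addition that the family is separated. Let $\delta\le\sigma_0\le1$ and $S=\sum_{\tau\in\cD_{\sigma_0}}|F_\tau|^2$. We claim that, with $c=1/(2d^3)$ and constants independent of $\sigma_0$,
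\begin{align}
\|P_\mu S\|_{u/2}&\lc\fC^2\min\{\mu,\sigma_0\}^cE^2,&&\mu\ge\delta,\label{Sa}\\
\|P_\mu S\|_{u/2}&\lc(\delta^{L-1}/\mu)^cE^2,&&\delta^{L-1}<\mu<\delta,\label{Sb}\\
\|P_{\le\mu}S\|_{u/2}&\lc E^2,&&\mu=\delta^{L-1}.\label{Sc}
\end{align}

If $\xi$ and $\xi'$ lie in the spectra of $F_\theta$ and $F_{\theta'}$, then
\[
|\phi_{L-1}(s_{\theta'},\xi-\xi')|\ge|s_\theta-s_{\theta'}|/(2B)-2B\delta .
\]
So the spectrum of $F_\theta\overline{F_{\theta'}}$ meets $\{|\eta|\le2\mu\}$ only if $|s_\theta-s_{\theta'}|\lc\mu+\delta$. Put $\sigma=\min\{\sigma_0,\max\{\mu,\delta\}\}$. In \eqref{Sa}--\eqref{Sc} we may then replace $S$ by $\sum_{\tau\in\cD_\sigma}g_\tau$, where $g_\tau$ is a sum of $O(1)$ products $F_\tau\overline{F_{\tau'}}$ with $\tau'\in\cD_\sigma$ and $|s_\tau-s_{\tau'}|\lc\sigma$. By Taylor's formula, $|\phi_1(s_\tau,\eta)|\lc\sigma^{L-1}$ on the spectrum of $g_\tau$.

If $\mu\ge\delta$, then $\sigma^{L-1}\le\sigma\mu$, because $L\ge3$. Apply Lemma \ref{high} to the $P_\mu g_\tau$ with $\eps=\sigma$ and $q=u/2$. By \eqref{coarse} the resulting bound is $\fC^2\sigma^{1/d^2-2d^2\vt}E^2$, which gives \eqref{Sa}.

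In \eqref{Sb} we have $\sigma=\delta$. Put $y=\delta^{L-1}/\mu\in(\delta^{L-2},1)$ and $\eps=\max\{\delta,y\}\le y^{1/d}$. Bernstein's inequality and Lemma \ref{high} with $q=v/2$ give
\[
\|P_\mu S\|_{u/2}\lc\mu^{2d\vt}\eps^{1/d^2}\delta^{\frac2v-1}\Big(\sum_\theta\|F_\theta\|_v^v\Big)^{2/v}\le y^{1/d^3-2d\vt}E^2 .
\]
The same computation, with the triangle and H\"older inequalities in place of the lemma, proves \eqref{Sc}.

\step{3} Fix $\sigma_0$, and let $\kappa\le\sigma_0$ be small. Choose $\sigma_1\le\kappa/B$ so that $\|\Gamma_J-\gamma_\circ\|_{C^d}\le\kappa$ whenever $\Gamma\in\fG$ and $|J|\le\sigma_1$. Call a $\delta$-family \emph{special} if its curve is such a $\Gamma_J$ and if, for some $\lambda$ with $1/B\le|\lambda|\le B$,
\[
|\phi_L(s_\theta,\xi)-\lambda|\le\kappa,\qquad|\phi_j(s_\theta,\xi)|\le\kappa\quad(L<j\le d)
\]
on the spectrum of each $F_\theta$. The rescalings of Step 1 take special families to special families.

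Consider a special family with $\delta\le\kappa$, and put $m=L-1$. If $\xi$ is within $\kappa$ of the spectrum of $F_\theta$, then the coefficients of the polynomial $\inn{\gamma_\circ'(t)}\xi$ are within $O(\kappa)$ of those of $\lambda(t-s_\theta)^m/m!$. In particular the family is separated.

Suppose that $\xi_1+\dots+\xi_m=\xi_1'+\dots+\xi_m'$ for such points, and let $s_i$, $s_i'$ be the corresponding values of $s_\theta$. Then the power sums of $(s_i)$ and $(s_i')$ of degrees $1,\dots,m$ agree up to $O(\kappa)$. These power sums determine an unordered $m$-tuple. By compactness, if $\kappa$ is small enough in terms of $\sigma_0$, we have $|s_i-s_i'|\le\sigma_0$ for all $i$ after reordering.

Let $Q$ be a cube of side $1/\kappa$. We have shown that each product $\prod_{i=1}^m\psi_QF_{\tau_i}$, with $\tau_i\in\cD_{\sigma_0}$, is orthogonal to all but at most $3^mm!$ of these products. Hence $\|\psi_QF\|_{2m}\lc\|\psi_QS^{1/2}\|_{2m}$. The inequalities of Bernstein and H\"older give
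\[
\|\psi_QF\|_u\lc\|\psi_QF\|_{2m}\lc\kappa^{-d(\frac1{2m}-\frac1u)}\big\||\psi_Q|^{1/2}S^{1/2}\big\|_u .
\]
Sum the $u$th powers over a tiling by such cubes. Then use \eqref{Sa}--\eqref{Sc}, noting that $P_\mu S=0$ for $\mu\gg1$. The result is
\begin{equation}\label{boot}
\|F\|_u^2\le C_0\,\kappa^{-2d(\frac1{2m}-\frac1u)}\big(1+\fC^2\sigma_0^c\log(2/\sigma_0)\big)E^2,
\end{equation}
where $C_0$ is independent of $\sigma_0$, $\kappa$, $u$ and $v$.

\step{4} Choose $\sigma_0$ with $C_0\sigma_0^c\log(2/\sigma_0)\le1/4$. Next choose $\kappa$ and $\sigma_1$ as in Step 3. Finally choose $u_0>2m$ so that the power of $\kappa$ in \eqref{boot} is at most $2$.

For $\delta_0>0$ let $\fC$ be the best constant in \eqref{dec1} over all special families with $\delta\ge\delta_0$. It is finite by the triangle and Bernstein inequalities. These also give a bound $C_\kappa$ for the families with $\delta>\kappa$. By \eqref{boot},
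\[
\fC^2\le\max\{C_\kappa^2,\ 2C_0+\fC^2/2\},
\]
so $\fC$ is bounded independently of $\delta_0$.

For a general family we may assume $\delta\le\sigma_1$. Split $[0,1]$ into the intervals of $\cD_{\sigma_1}$ and rescale each of them. Then cut every $F_\theta$ by a fixed smooth partition of unity of width $\kappa$ in the variable $\phi_L(s_\theta,\xi)$. These cutoffs are uniformly bounded on $L^v$, and we obtain $O(1)$ special families. This proves \eqref{dec1}. Now Step 2 applies to every separated family with $\fC\lc1$ and $\sigma_0=1$, and \eqref{dec2} follows from \eqref{Sa}, \eqref{Sb} and \eqref{dec1}.
\end{proof}

\begin{corollary}\label{supercrit}
For $2L-2<p<\infty$ there is $c>0$ such that every $\delta$-family satisfies
\[
\|F\|_p\lc\delta^{\frac Lp-1+c}\Big(\sum_\theta\|F_\theta\|_p^p\Big)^{1/p}.
\]
\end{corollary}

\begin{proof}
Take bump functions $b_\theta$ with uniformly integrable kernels which equal $1$ on the plates \eqref{plate} and are supported in the plates defined with $2B$. Let $u\in(2L-2,p)$ be close to $2L-2$. By \eqref{dec1} with $v=u$, the map $(G_\theta)\mapsto\sum b_\theta(D)G_\theta$ has norm $O(\delta^{1/u-1/2})$ from $\ell^u(L^u)$ to $L^u$, and $1/u-1/2>L/u-1$. Interpolate with the bound $O(\delta^{-1})$ from $\ell^\infty(L^\infty)$ to $L^\infty$.
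\end{proof}

\section{$L^p$ regularity for nondegenerate curves}\label{reg}

We prove Theorem \ref{main} with a bound that is uniform when $\gamma$ ranges over an admissible family and $\|\chi\|_\infty+\operatorname{Var}\chi\le1$. Until the last paragraph of this section,
\[
p=2d-2 .
\]
After cutting the curve into boundedly many arcs and rescaling, we may assume that $I_0=[0,1]$ and that $\gamma$ is close to $\gamma_\circ$ in $C^d$. Then, for a small $c>0$,
\begin{equation}\label{close}
\max_{j<d}|\phi_j(s,\xi)|\le c|\xi|\text{ for one }s\quad\Longrightarrow\quad|\phi_d(s,\xi)|\gtrsim|\xi|\text{ for all }s.
\end{equation}
Our goal is the estimate
\begin{equation}\label{goal}
\Big\|\sum_{d\le k\le k_1}2^{k/p}\cA P_{2^k}f\Big\|_p\lc\|f\|_p,
\end{equation}
uniformly in $k_1$. All values of $k$ below lie in this finite range.

\head{Decomposition into tiles.}
We decompose according to the distance to a cone, as in \cite{PS}, and repeat this at each level of the hierarchy of nondegeneracy conditions of \cite{KLO2}. A related multi-parameter decomposition appears in \cite{GMO}.

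For a dyadic interval $J$ let $A_J$ be the operator with multiplier
\[
a_J(\xi)=\int_Je^{-i\inn{\gamma(s)}\xi}\chi(s)\,ds .
\]
A \emph{piece of order $L$} is a triple $(I,\Lambda_I,m)$ consisting of a dyadic interval, a number $\Lambda_I\ge1$ and a multiplier, such that for $s\in I$ and $\xi\in\supp m$
\begin{align}
\max_{1\le j\le d}|I|^j|\phi_j(s,\xi)|&\lc\Lambda_I,\label{P1}\\
\max_{1\le j\le L}|I|^j|\phi_j(s,\xi)|&\gtrsim\Lambda_I\qquad\text{if }\Lambda_I\ge2^d.\label{P2}
\end{align}
It represents the operator $A_Im(D)$. Thus $\cA P_{2^k}$ is represented by a piece of order $d$ with $I=[0,1]$ and $\Lambda_I=2^k$. We now split a piece of order $L\ge3$ into pieces of order $L-1$, its \emph{children}, and give each child an index $\ell_L$.

If $\Lambda_I<2^d$, the only child is the piece itself, with $\ell_L=0$. Otherwise let $N\ge1$ be the largest integer with $2^{-LN}\Lambda_I\ge1$. For dyadic $J\subset I$ with $|J|=2^{-\ell}|I|$, $0\le\ell\le N$, put $\Lambda_J=2^{-L\ell}\Lambda_I$ and
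\[
\zeta_J(\xi)=\prod_{j=1}^{L-1}\zeta\Big(\frac{|J|^j\phi_j(s_J,\xi)}{C_L\Lambda_J}\Big)\quad\text{if }\ell<N,\qquad\zeta_J=0\quad\text{if }\ell=N .
\]
Here $C_L$ is a large constant, so that $\zeta_I=1$ on $\supp m$. Let $J^*$ be the dyadic interval of length $2|J|$ containing $J$. The children are the triples
\[
\big(J,\ \Lambda_J,\ m\,(\zeta_{J^*}-\zeta_J)\big),\qquad1\le\ell\le N,
\]
with $\ell_L=\ell$. By telescoping, their operators add up to $A_Im(D)$.

We check that the children have order $L-1$. Let $\xi$ be in the support of a child. By \eqref{P1} for the parent, $|J|^j|\phi_j(s,\xi)|\lc\Lambda_J$ for $j\ge L$ and $s\in I$, with a constant independent of $C_L$. Since $\zeta_J$ and $\zeta_{J^*}$ do not both vanish, Taylor's formula gives \eqref{P1} for the child.

If $\ell=N$, then $\Lambda_J<2^d$ and \eqref{P2} is void. If $\ell<N$, then $\zeta_J$ and $\zeta_{J^*}$ are not both $1$, so $\max_{j<L}|J|^j|\phi_j(s',\xi)|\ge C_L\Lambda_J$ for $s'=s_J$ or $s'=s_{J^*}$. Taylor expansion about any $s\in J$ gives
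\[
C_L\Lambda_J\le C\big(\max_{j<L}|J|^j|\phi_j(s,\xi)|+\Lambda_J\big)
\]
with $C$ independent of $C_L$. This yields \eqref{P2} once $C_L\ge2C$.

Let $\ell_0$ be a large constant. If $\ell_L\ge\ell_0$, then \eqref{P1} for the child and \eqref{P2} for the parent force
\begin{equation}\label{P3}
|I|^L|\phi_L(s_J,\xi)|\approx\Lambda_I
\end{equation}
on the support of the child. By \eqref{resc}, the map $\Lambda_I^{-1}\cL_I^T$ then carries the supports of the children with this index into the plates \eqref{plate} for $\gamma_I$, with $\delta=2^{-\ell_L}$ and $B\lc1$.

Carry out the splitting for $L=d,d-1,\dots,3$. We call the resulting pieces $\om=(J_\om,\Lambda,m_\om)$ of order $2$ \emph{tiles}. To a tile we attach the numbers
\[
\Lambda=2^{k-\sum_LL\ell_L},\qquad\rho=|J_\om|=2^{-\sum_L\ell_L},\qquad r=\rho/\Lambda,\qquad\nu=\sum_{L<d}\ell_L .
\]
(For $d=3$ there is only one splitting, and $\nu=0$.) We have $r\le\rho\le1$ and
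\begin{equation}\label{numbers}
2^kr\rho^{d-1}\le2^{-\nu},\qquad1/r\le2^{k-(d-1)\ell_d}\le2^{d\nu}/r .
\end{equation}
In particular $1/r\le2^{k-2}$, since $\ell_d\ge1$. For the tile and each of its ancestors,
\begin{equation}\label{anc}
|I|/\Lambda_I\le r,\qquad|I|^2/\Lambda_I\le r\rho .
\end{equation}

From now on fix $\ell_3,\dots,\ell_{d-1}$. Let $\Omega$ be the set of tiles with these indices, and put $T_\om=2^{k/p}A_{J_\om}m_\om(D)$. The number of choices of indices with a given $\nu$ is polynomial in $\nu$, so \eqref{goal} will follow from
\begin{equation}\label{goal2}
\Big\|\sum_{\om\in\Omega}T_\om f\Big\|_p\lc2^{-c\nu}\|f\|_p .
\end{equation}
Let $\Omega_r$ and $\Omega_{r,k}$ be the subsets of $\Omega$ with given $r$, and with given $r$ and $k$. Note that $r$ and $k$ determine $\ell_d$ and $\rho$.

For a dyadic interval $\tau$, let $M_\tau$ be the linear map which fixes $\gamma'(s_\tau)$ and multiplies the vectors orthogonal to it by $|\tau|$. Put
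\[
W_{\tau,R}(x)=\det(RM_\tau)^{-1}\big(1+|(RM_\tau)^{-1}x|\big)^{-2d}.
\]
Since $w(x)(1+|x|)^{2d}$ is integrable,
\begin{equation}\label{wW}
w_t*W_{\tau,R}\lc W_{\tau,R}\qquad\text{if }t\le R|\tau| .
\end{equation}

\begin{lemma}\label{tiles}
(i) The $2/(r\rho)$-neighborhoods of the sets $\supp m_\om$, $\om\in\Omega_{r,k}$, have bounded overlap. So do the $1/r$-neighborhoods of the sets $\supp m_\om$, $\om\in\Omega_r$.

(ii) $\sum_{\om\in\Omega}(r\rho)^{-1}|a_{J_\om}(\xi)m_\om(\xi)|^2\lc1$ for all $\xi$.

(iii) The kernels of the $m_\om(D)$ are uniformly bounded in $L^1$, and for every dyadic $\tau$
\[
\sum_{\om\in\Omega_r,\ J_\om\subset\tau}|m_\om(D)f|^2*W_{\tau,r}\lc|f|^2*W_{\tau,r}.
\]
\end{lemma}

\begin{proof}
(i) Consider the tiles in $\Omega_{r,k}$ whose supports come within $2/(r\rho)$ of a given point. It suffices to show that a piece $(I,\Lambda_I,m)$ of order $L$ has only $O(1)$ children from which such tiles descend. This is clear if $\ell_L<\ell_0$.

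Otherwise let $J,J'$ be the intervals of two such children. By \eqref{anc} their supports contain points $\xi,\xi'$ with
\[
|\xi-\xi'|\lc\Lambda_J|J|^{-2}\le\Lambda_J|J|^{1-L}=|J|\,\Lambda_I|I|^{-L}.
\]
Thus $|\phi_{L-1}(s,\xi)|\lc|J|\Lambda_I|I|^{-L}$ both at $s=s_J$ and at $s=s_{J'}$. By \eqref{P3} and the equicontinuity of the $\gamma_I^{(L)}$, we have $|\phi_L(s,\xi)|\gtrsim\Lambda_I|I|^{-L}$ for $s\in I$ with $|s-s_J|\le c|I|$. Hence either $|s_J-s_{J'}|\lc|J|$ or $|s_J-s_{J'}|>c|I|$. This proves the first assertion. The second follows because $1/r\le2^{k-2}$.

(ii) We first note that $|a_{J_\om}|\lc\rho\Lambda^{-1/2}=(r\rho)^{1/2}$ on $\supp m_\om$. This is trivial if $\Lambda<2^d$. Otherwise \eqref{P1} and \eqref{P2} allow us to split $J_\om$ into $O(1)$ intervals, on each of which $|\phi_2|\gtrsim\Lambda\rho^{-2}$ or $|\phi_1|\gtrsim\Lambda\rho^{-1}$. We then use van der Corput's lemma or integrate by parts. So each term in (ii) is $O(1)$.

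Fix $\xi$ and one of the $O(1)$ relevant values of $k$. By (i), each value of $\ell_d$ contributes $O(1)$ terms. Let $\bar\ell$ be the largest value that contributes, and let $\bar s$ be a point in the interval of a corresponding tile. By \eqref{P1} for its ancestor of order $d-1$, and Taylor's formula,
\[
|\phi_j(s,\xi)|\lc2^k\big(2^{-\bar\ell}+|s-\bar s|\big)^{d-j},\qquad s\in[0,1],\ 1\le j\le d .
\]
Let $\om$ be a contributing tile with $\ell_d\le\bar\ell-C$, where $C$ is large, and let $s\in J_\om$. Comparing the last display with \eqref{P2} for the ancestor of $\om$ of order $d-1$, we get $|s-\bar s|\gtrsim2^{-\ell_d}\gg2^{-\bar\ell}$. By \eqref{close}, the term of highest order then dominates the Taylor expansion of $\phi_1$ about $\bar s$, and
\[
|\phi_1(s,\xi)|\gtrsim2^k|s-\bar s|^{d-1}\gtrsim1/r .
\]
Since $|\phi_2|\lc1/(r\rho)$ on $J_\om$, integration by parts gives $|a_{J_\om}(\xi)|\lc r$. The corresponding term in (ii) is therefore $O(1/\Lambda)$. As $\ell_d$ varies, the numbers $\Lambda\ge1$ are distinct powers of $2$, and (ii) follows.

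(iii) The function $m_\om$ is a signed sum of $O(1)$ products. Each consists of the multiplier of $P_{2^k}$ and $O(1)$ factors $\zeta(\inn y\xi)$, where $y=|I|^j\gamma^{(j)}(s_I)/(C_L\Lambda_I)$, $I\supset J_\om$, and \eqref{anc} holds. This gives the kernel bound.

Let $J_\om\subset\tau$. Then $2^{-k}\le r|\tau|$ and $|(rM_\tau)^{-1}y|\lc1$ by \eqref{anc}; for $j=1$ we also use $\gamma'(s_I)=\gamma'(s_\tau)+O(|I|+|\tau|)$. So the functions $\tilde m_\om=m_\om\circ(rM_\tau)^{-1}$ have uniformly bounded derivatives of order at most $d$. By (i) their supports have bounded overlap. The Leibniz rule shows that $(h_\om)\mapsto\sum\tilde m_\om h_\om$ is bounded from $\ell^2(L^2_d)$ to $L^2_d$. By duality and Plancherel's theorem,
\[
\sum_\om\int|\tilde m_\om(D)f|^2(1+|x|)^{-2d}\,dx\lc\int|f|^2(1+|x|)^{-2d}\,dx .
\]
A change of variables and a translation give the assertion.
\end{proof}

\head{Two estimates for the tiles.}
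For a family $\bF=(F_\om)_{\om\in\Omega_r}$ we introduce the quantities
\begin{align*}
Y_k(\bF)&=\delta^{\frac1p-\frac12}\Big(\sum_{I\in\cD_\delta}\Big\|\sum_{\om\in\Omega_{r,k},\,J_\om\subset I}F_\om\Big\|_p^p\Big)^{1/p},\qquad\delta=2^{-\ell_d},\\
X_{\sigma,R}(\bF)&=\sigma^{\frac1p-\frac12}\Big(\sum_{\tau\in\cD_\sigma}\Big\|\Big(\sum_{\om\in\Omega_r,\,J_\om\subset\tau}|F_\om|^2*W_{\tau,R}\Big)^{1/2}\Big\|_p^p\Big)^{1/p},
\end{align*}
with $Y_k=0$ if $\Omega_{r,k}$ is empty. The second is in the spirit of the wave envelope expressions of \cite{GWZ}. Write $\bT_rf=(T_\om f)_{\om\in\Omega_r}$.

\begin{proposition}\label{XY}
There is $c_1>0$ such that, for all $\sigma\le1\le K$,
\begin{align}
\sum_{r,k}Y_k(\bT_rf)^p&\lc2^{-c_1\nu p}\|f\|_p^p,\label{Y}\\
\sum_{r\le\sigma/K}X_{\sigma,Kr}(\bT_rf)^p&\lc2^{-\nu}K^{1-p/2}\|f\|_p^p.\label{X}
\end{align}
\end{proposition}

\begin{proof}
Put $H_\om=\rho^{-1}A_{J_\om}m_\om(D)f$. Lemma \ref{tiles} gives $\|H_\om\|_\infty\lc\|f\|_\infty$ and $\sum_\Omega\Lambda\|H_\om\|_2^2\lc\|f\|_2^2$. By interpolation, $\sum_\Omega\Lambda\|H_\om\|_p^p\lc\|f\|_p^p$. Moreover
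\[
T_\om f=\Big(\prod_{L=3}^d2^{-\ell_L(1-L/p)}\Big)\Lambda^{1/p}H_\om .
\]
Apply Corollary \ref{supercrit} successively for $L=d-1,\dots,3$ to the inner sums in $Y_k$. This is justified by the remark after \eqref{P3}; when $\ell_L<\ell_0$ we use the triangle inequality instead. The $L$th application costs $O(2^{\ell_L(1-L/p-c_1)})$. The factor $\delta^{1/p-1/2}$ in $Y_k$ equals $2^{\ell_d(1-d/p)}$, because $p=2d-2$. This proves \eqref{Y}.

For \eqref{X} put $R=Kr$, $\tilde T_\om=(r\rho)^{-1/2}A_{J_\om}m_\om(D)$ and
\[
G_{r,\tau}f=\Big(\sum_{\om\in\Omega_r,\,J_\om\subset\tau}|\tilde T_\om f|^2*W_{\tau,R}\Big)^{1/2},\qquad\tau\in\cD_\sigma,\quad R\le\sigma .
\]
Lemma \ref{tiles}(ii) gives $\sum_{r,\tau}\|G_{r,\tau}f\|_2^2\lc\|f\|_2^2$. We claim that
\begin{equation}\label{Ginfty}
\|G_{r,\tau}f\|_\infty^2\lc(\sigma/R)\|f\|_\infty^2 .
\end{equation}

Let $\|f\|_\infty=1$, and let $V$ be the image of the unit ball under $RM_\tau$. By translation invariance it suffices to bound the average of $\sum_\om|\tilde T_\om f|^2$ over $V$. Since $|M_\tau^{-1}\gamma'(s)|\lc1$ on $\tau$, the set $3V-\gamma(\tau)$ has measure $O(|V|\sigma/R)$. Let $f_1$ be the restriction of $f$ to this set, and $f_2=f-f_1$. The $L^2$ bound shows that $f_1$ contributes $O(\sigma/R)$.

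For $f_2$, the Cauchy--Schwarz inequality gives
\[
\sum_\om|\tilde T_\om f_2(x)|^2\lc\frac1r\int_\tau\sum_\om|m_\om(D)f_2(x-\gamma(s))|^2\,ds .
\]
If $s\in\tau$ and $y\in V-\gamma(s)$, then $f_2$ vanishes on $y+V$, so $|f_2|^2*W_{\tau,r}(y)\lc r/R$. We also have $1_V\lc1_V*W_{\tau,r}$. By Lemma \ref{tiles}(iii), the average of $\sum_\om|m_\om(D)f_2|^2$ over $V-\gamma(s)$ is therefore $O(r/R)$. This proves \eqref{Ginfty}.

Now interpolate the two bounds for the sublinear map $f\mapsto((R/\sigma)^{1/2}G_{r,\tau}f)_{r,\tau}$, giving the component $(r,\tau)$ the measure $(\sigma/R)\,dx$. We obtain
\[
\sum_{r,\tau}(R/\sigma)^{p/2-1}\|G_{r,\tau}f\|_p^p\lc\|f\|_p^p .
\]
Finally $T_\om=(2^kr\rho^{d-1})^{1/p}\,r^{1/2-1/p}\,\tilde T_\om$, and \eqref{X} follows from \eqref{numbers}.
\end{proof}

\head{Summation at a fixed spatial scale.}
We next combine all the tiles in $\Omega_r$, in a norm slightly stronger than $L^p$. The use of the sharp function to sum over frequencies follows \cite{Se,PS,PRS}.

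\begin{proposition}\label{flat}
Let $u>p$ be sufficiently close to $p$, and put $\vt=1/p-1/u$. Suppose that for each $\om\in\Omega_r$ the spectrum of $F_\om\in L^p$ lies within $1/r$ of $\supp m_\om$. Then
\[
r^{d\vt}\Big\|\sum_{\om\in\Omega_r}F_\om\Big\|_u\lc(1+\nu)2^{d^2\vt\nu}\Big(\sum_kY_k(\bF)^p\Big)^{1/p}+\sum_{r\le\sigma\le1}\sigma^cX_{\sigma,r}(\bF).
\]
\end{proposition}

\begin{proof}
Put $F^k=\sum_{\om\in\Omega_{r,k}}F_\om$ and $E_k=(2^{d\nu}/r)^{d\vt}Y_k(\bF)$. The spectrum of $F^k$ lies in $\{2^{k-2}\le|\xi|\le2^{k+2}\}$. Let $\rho_k$ be the value of $\rho$ on $\Omega_{r,k}$, and write
\[
|F^k|^2=P_{\le1/(r\rho_k)}(|F^k|^2)+\sum_ih_{k,i},
\]
where $h_{k,i}=P_{2^{k-i}}(|F^k|^2)$ if $2^{k-i}>1/(r\rho_k)$, and $h_{k,i}=0$ otherwise. By \eqref{orth} and Lemma \ref{tiles}(i), the first term is dominated by
\[
b_k=\sum_{\om\in\Omega_{r,k}}|F_\om|^2*w_{r\rho_k}.
\]
Set $b=\sum_kb_k$.

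\step{1} We claim that, for $i\ge1$,
\begin{equation}\label{single}
\|F^k\|_u\lc E_k,\qquad\|h_{k,i}\|_{u/2}\lc\min\{1,2^{d\nu-i/d}\}^cE_k^2 .
\end{equation}
Let $\delta=2^{-\ell_d}=2^\nu\rho_k$ and $\mu=2^{-i}$. If $h_{k,i}\ne0$, then $\mu\ge\rho_k^{d-2}$ by \eqref{numbers}. Hence
\[
\delta^{d-1}/\mu\le2^{d\nu}\rho_k\le2^{d\nu-i/d}.
\]
If $\ell_d<\ell_0$, the last quantity is $\gtrsim1$, and \eqref{single} follows from Bernstein's inequality.

If $\ell_d\ge\ell_0$, consider the inner sums in $Y_k(\bF)$, evaluated at $2^{-k}x$. They form a separated $\delta$-family with $L=d$, by \eqref{P1}, \eqref{close} and the inequality $1/r\le2^k\delta^{d-1}$. Undoing the dilation turns the quantity $E$ in \eqref{dec1} into $(2^k\delta^{d-1})^{d\vt}Y_k(\bF)\le E_k$. So \eqref{single} follows from Proposition \ref{decoupling}.

\step{2} Let $M_{HL}$ be the Hardy--Littlewood maximal operator, and consider the ball with center $x$ and radius $2^{-j}$. For $k\le j$, the oscillation of $F^k$ on this ball is $O(2^{k-j}M_{HL}F^k(x))$. By \eqref{orth}, the mean square of $\sum_{k>j}F^k$ over the ball is dominated by
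\[
\sum_{k>j}|F^k|^2*w_{2^{-j}}(x)\lc M_{HL}b(x)+\sum_{i\ge1}i\,\sup_kM_{HL}h_{k,i}(x).
\]
Here we used that $h_{k,i}*w_{2^{-j}}=0$ unless $k<j+i$. These bounds do not depend on $j$, so they control the sharp function of $\sum_kF^k$.

Apply the Fefferman--Stein inequality $\|G\|_u\lc\|G^\#\|_u$ \cite{FS}, replace the suprema in $k$ by $\ell^u$ and $\ell^{u/2}$ norms, and use \eqref{single}. Since $\sum_{i\ge1}i\min\{1,2^{d\nu-i/d}\}^c\lc(1+\nu)^2$ and $\ell^p\subset\ell^u$, we get
\begin{equation}\label{sharp}
\Big\|\sum_kF^k\Big\|_u\lc\|b\|_{u/2}^{1/2}+(1+\nu)\Big(\sum_kE_k^p\Big)^{1/p}.
\end{equation}

\step{3} It remains to estimate $b$. Let $\sigma<1$ and $\mu=1/(r\sigma)$. In view of the spectrum of $w$, only tiles with $\rho\le\sigma$ contribute to $P_\mu b$. In particular $P_\mu b=0$ if $\sigma<r$. Thus
\[
P_\mu b=\sum_{\tau\in\cD_\sigma}P_\mu b^\tau,\qquad b^\tau=\sum_{\om\in\Omega_r,\,J_\om\subset\tau}|F_\om|^2*w_{r\rho}.
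\]
By \eqref{P1}, $|\phi_1(s_{J_\om},\eta)|\lc1/r$ on the spectrum of $|F_\om|^2$. On the spectrum of $P_\mu b^\tau$ we therefore have $|\phi_1(s_\tau,\eta)|\lc1/r=\sigma\mu$, and hence $|rM_\tau\eta|\lc1$. So $P_\mu b^\tau=P_\mu(\Phi*b^\tau)$ for a function $\Phi$ with $|\Phi|\lc W_{\tau,r}$. By \eqref{wW},
\[
\|P_\mu b^\tau\|_{p/2}\lc\Big\|\sum_{\om\in\Omega_r,\,J_\om\subset\tau}|F_\om|^2*W_{\tau,r}\Big\|_{p/2}.
\]
Bernstein's inequality and Lemma \ref{high}, with $\eps=\sigma$ and $q=p/2$, now give
\[
\|P_\mu b\|_{u/2}\lc(r\sigma)^{-2d\vt}\sigma^{1/d^2}X_{\sigma,r}(\bF)^2 .
\]
Similarly, Bernstein's inequality and \eqref{wW} give $\|P_{\le1/r}b\|_{u/2}\lc r^{-2d\vt}X_{1,r}(\bF)^2$. For $\vt\le1/(4d^3)$ we sum over $\sigma$ and insert the result in \eqref{sharp}.
\end{proof}

\head{Proof of Theorem \ref{main}.}
Put $U_r=\sum_{\om\in\Omega_r}T_\om f$. Fix $u$ as in Proposition \ref{flat}, with $d^2\vt\le c_1/2$. We use the mixed norms
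\[
\|G\|_{q,R}=\Big(\sum_Q|Q|\Big(\frac1{|Q|}\int_Q|G|^q\Big)^{p/q}\Big)^{1/p},
\]
where $Q$ runs over the dyadic cubes of side $R$. Define
\[
\beta_r=\|U_r\|_{u,r}+\sup_{1\le K\le1/r}K^{1/8}\|U_r\|_{2,Kr}.
\]
We claim that
\begin{equation}\label{betas}
\sum_r\beta_r^p\lc2^{-c\nu p}\|f\|_p^p .
\end{equation}

For the first term, apply Proposition \ref{flat} to $\psi_Q\bT_rf$ for each dyadic cube $Q$ of side $r$, and take the $\ell^p$ norm in $Q$. Since $\sum_Q|\psi_Q|^2\lc1$ and $p\ge2$,
\[
\sum_QY_k(\psi_Q\bF)^p\lc Y_k(\bF)^p,\qquad\sum_QX_{\sigma,r}(\psi_Q\bF)^p\lc X_{\sigma,r}(\bF)^p .
\]
So $\|U_r\|_{u,r}$ is bounded by the right side of the inequality in Proposition \ref{flat}, with $\bF=\bT_rf$. We sum in $r$ using \eqref{Y}, and \eqref{X} with $K=1$.

For the second term, \eqref{orth} and Lemma \ref{tiles}(i) give $\|U_r\|_{2,Kr}\lc X_{1,Kr}(\bT_rf)$. We use \eqref{X} with $\sigma=1$ and sum in $K$, which is possible because $1-p/2\le-p/4$. This proves \eqref{betas}.

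Define $q\in(2,p)$ by $1/q+1/u=2/p$, and $t\in(0,1)$ by $1/q=t/2+(1-t)/p$. Note that $\|U_r\|_{p,R}=\|U_r\|_p\le\beta_r$. For $r\le R\le1$, H\"older's inequality gives
\[
\|U_rU_R\|_{p/2}\le\|U_r\|_{q,R}\|U_R\|_{u,R}\le\|U_r\|_{2,R}^t\|U_r\|_p^{1-t}\beta_R\le(r/R)^{t/8}\beta_r\beta_R .
\]
Since $p$ is an integer, it follows that
\begin{align*}
\Big\|\sum_rU_r\Big\|_p^p&\lc\sum_{r_1\le\dots\le r_p}\|U_{r_1}U_{r_p}\|_{p/2}\prod_{1<i<p}\|U_{r_i}\|_p\\
&\le\sum_{r_1\le\dots\le r_p}(r_1/r_p)^{t/8}\sum_{i=1}^p\beta_{r_i}^p\ \lc\ \sum_r\beta_r^p .
\end{align*}
This proves \eqref{goal2}, and hence \eqref{goal}. Let $k_1\to\infty$ and add the bounded operator $\cA P_{\le2^{d-1}}$. By Mikhlin's theorem, $\cA:L^p\to L^p_{1/p}$ is bounded for $p=2d-2$.

The other exponents follow by analytic interpolation. Van der Corput's lemma gives the $L^2\to L^2_{1/d}$ bound, and hence the range $2\le p\le2d-2$. The operators $(1-\Delta)^{iy}\cA$ map $L^\infty$ to $BMO$ with norms of polynomial growth in $y\in\R$. By the interpolation theorem of \cite{FS}, this gives the range $2d-2<p<\infty$. \qed

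\section{Extension to curves of finite type}\label{ft}

We prove the positive part of Theorem \ref{finite}, using the rescaling of \cite[\S3]{PS}. We may assume that $n>d$ and $\alpha>0$. By compactness it suffices to work in a small one-sided neighborhood of a point, which we take to be $0\le s\le2^{1-j_0}$. After an affine change of coordinates in $\R^d$,
\begin{equation}\label{normal}
\gamma_i(s)=s^{n_i}+o(s^{n_i}),\qquad1\le n_1<\dots<n_d\le n,
\end{equation}
where $n_d$ is the type at $0$. Put
\[
\Delta_jx=(2^{jn_1}x_1,\dots,2^{jn_d}x_d),\qquad\Gamma_j(t)=\Delta_j\gamma(2^{-j}t).
\]
By Taylor's formula, the $\Gamma_j$ converge in $C^d([1,2])$ to the nondegenerate curve $(t^{n_1},\dots,t^{n_d})$. So for large $j_0$ the curves $\Gamma_j(1+\cdot)$, $j\ge j_0$, form an admissible family. The multiplier of $\cA$ is
\[
a(\xi)=\sum_{j\ge j_0}2^{-j}a_j(\Delta_j^{-1}\xi),\qquad a_j(\xi)=\int_1^2e^{-i\inn{\Gamma_j(t)}\xi}\chi(2^{-j}t)\,dt .
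\]
By \S\ref{reg}, the functions $(1+|\xi|^2)^{\alpha_d(p)/2}a_j(\xi)$ are $L^p$ multipliers, uniformly in $j$.

By the Marcinkiewicz multiplier theorem it suffices to show that, for each $i$,
\[
|\xi_i|^\alpha a(\xi)=\sum_j2^{j(n_i\alpha-1)}m_j(\Delta_j^{-1}\xi),\qquad m_j(\xi)=|\xi_i|^\alpha a_j(\xi),
\]
is an $L^p$ multiplier. The same theorem shows that the $m_j$ have bounded multiplier norms. So the series converges unless $i=d$ and $\alpha=1/n_d=1/n$. In that case $\alpha<\alpha_d(p)$ by hypothesis (ii), and we use an argument of the kind introduced in \cite{Ca,Se}.

Split $m_j$ smoothly into parts where $1+|\xi|\approx2^l$ and $|\xi_d|\approx2^{l-l'}$, with $l,l'\ge0$. Fix $l,l'$ and put $N=1+l+l'$. The corresponding part has multiplier norm $O(2^{(l-l')\alpha-l\alpha_d(p)})=O(2^{-cN})$. Its kernel and the gradient of its kernel are $O(2^{CN}(1+|x|)^{-d-1})$.

Let $S_j$ be the operator whose multiplier is this part composed with $\Delta_j^{-1}$. These multipliers are supported where $|\xi_d|\approx2^{l-l'+jn}$. Hence any sum of distinct $S_j$ has norm $O(2^{-cN})$ on $L^2$, which settles the case $p=2$. For the same reason,
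\[
\Big(\sum_j\|S_jf\|_p^p\Big)^{1/p}\lc2^{-cN}\|f\|_p .
\]

Let $p>2$, and form the sharp function with respect to the nested grids of boxes $Q=\Delta_k^{-1}(z+[0,1)^d)$, $z\in\mathbb Z^d$. Let $M_s$ be the strong maximal operator, let $x\in Q$, and let $C'$ be large. We divide a finite sum $\sum_jS_jf$ into three ranges.

The terms with $|j-k|\le C'N$ contribute $O(N\sup_jM_sS_jf(x))$ to the mean oscillation on $Q$. For $j<k-C'N$, the gradient bound shows that $S_jf$ oscillates on $Q$ by $O(2^{CN+j-k}M_sf(x))$. For $j>k+C'N$, the kernel bound gives $|S_j(f1_{(3Q)^c})|\lc2^{CN+k-j}M_sf$ on $Q$, and we apply the $L^2$ bound to the sum of the $S_j(f1_{3Q})$. Altogether,
\[
\Big(\sum_jS_jf\Big)^\#\lc N\sup_jM_sS_jf+2^{-cN}\big((M_s|f|^2)^{1/2}+M_sM_sf\big).
\]
The Fefferman--Stein inequality for these grids gives $\|\sum_jS_jf\|_p\lc N2^{-cN}\|f\|_p$. This is summable in $l$ and $l'$. \qed

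\section{Necessary conditions}\label{nec}

We prove the converse in Theorem \ref{finite}. The construction superposes examples of the kind used in \cite{OS,BGHS1} at many scales, in the spirit of \cite{Ch}.

Suppose that $\cA:L^p\to L^p_\alpha$ is bounded, with $\alpha>0$. We may assume that the distinguished point is $s=0$, that \eqref{normal} holds with $n_d=n$, and that $\chi(0)>0$. Multiplying the kernel of $\cA$ by a function in $C_0^\infty(\R^d)$ preserves boundedness, by Fourier inversion, since the norms of modulations on $L^p_\alpha$ grow polynomially. As $\gamma$ is injective, we may thus assume that $\chi\ge0$, that $\chi\gtrsim1$ near $0$, and that $\chi$ is supported in a neighborhood of $0$ on which $|\gamma_1(s)|\approx|s|^{n_1}$ and $|\gamma_1'(s)|\approx|s|^{n_1-1}$.

For $\xi\in\R^d$ and $g\in L^p(\R)$ let
\[
B_\xi g(y)=|\xi_d|^\alpha\int g(y-\gamma_1(s))e^{-i\inn{\gamma(s)}\xi}\chi(s)\,ds .
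\]
The operator $|D_d|^\alpha\cA$ is bounded on $L^p$, and hence on $L^p(\ell^2)$ by the Marcinkiewicz--Zygmund theorem. Apply it to the functions $e^{i\inn x{\xi^m}}g_m(x_1)\Psi(\eps x_2,\dots,\eps x_d)$, where $\xi^m_d\ne0$ and $\widehat\Psi\in C^\infty_0$, and let $\eps\to0$. We obtain, for all finite families,
\begin{equation}\label{vv}
\Big\|\Big(\sum_m|B_{\xi^m}g_m|^2\Big)^{1/2}\Big\|_{L^p(\R)}\lc\Big\|\Big(\sum_m|g_m|^2\Big)^{1/2}\Big\|_{L^p(\R)}.
\end{equation}

Fix a large $j$, a scale $r\le1$ and $\sigma\in\{r,1\}$. Divide $[1,2]$ into intervals $J$ of length $\sigma$. For each $J$ choose $\eta_J$ of length $r^{-1}\sigma^{1-d}$, orthogonal to $\Gamma_j',\dots,\Gamma_j^{(d-1)}$ at the midpoint of $J$. Its last coordinate is comparable in size to $|\eta_J|$, because $(t^{n_1},\dots,t^{n_{d-1}})$ is nondegenerate in $\R^{d-1}$. By Taylor's formula, $|\inn{\Gamma_j'(t)}{\eta_J}|\lc1/r$ on $J$.

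Let $\Gamma_{j,1}$ be the first component of $\Gamma_j$. Define $\Theta_J$ on $\tilde J=-\Gamma_{j,1}(J)$ by
\[
\Theta_J(-\Gamma_{j,1}(t))=\inn{\Gamma_j(t)}{\eta_J},\qquad t\in J .
\]
It has Lipschitz constant $O(1/r)$. For $|\lambda|\le1$ set
\[
g_{J,\lambda}(y)=r^{1/p}\big(1_{\tilde J}\,e^{i\lambda\Theta_J}\big)(2^{jn_1}y),\qquad\xi_{J,\lambda}=\lambda\Delta_j\eta_J .
\]
Let $|y|\le cr2^{-jn_1}$. The substitution $s=2^{-j}t$ gives
\[
|B_{\xi_{J,\lambda}}g_{J,\lambda}(y)|\approx2^{j(n\alpha-1)}r^{1/p}\big(r^{-1}\sigma^{1-d}\big)^\alpha\,|\lambda|^\alpha\,|\widehat\varrho(\lambda)| .
\]
Here $\varrho$ is the image of the positive measure $1_{\tilde J}(2^{jn_1}y-\Gamma_{j,1}(t))\chi(2^{-j}t)\,dt$ under the map
\[
t\mapsto\inn{\Gamma_j(t)}{\eta_J}-\Theta_J\big(2^{jn_1}y-\Gamma_{j,1}(t)\big).
\]

The total mass of $\varrho$ is $O(\sigma)$. The middle half of $J$ is mapped into a bounded interval, so $\varrho([-C,C])\gtrsim\sigma$. Positivity of the Fej\'er kernel gives $\int_{-1}^1|\widehat\varrho|^2\,d\lambda\gtrsim\sigma^2$. As $|\widehat\varrho|\lc\sigma$, the same lower bound holds with the weight $|\lambda|^{2\alpha}$. Consequently, for $|y|\le cr2^{-jn_1}$,
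\[
\sum_J\int_{-1}^1|B_{\xi_{J,\lambda}}g_{J,\lambda}(y)|^2\,d\lambda\gtrsim Z_j(r)^2,
\]
where
\[
Z_j(r)=\begin{cases}2^{j(n\alpha-1)}\,r^{\frac1p-\alpha}&\text{if }\sigma=1,\\2^{j(n\alpha-1)}\,r^{\frac12+\frac1p-d\alpha}&\text{if }\sigma=r.\end{cases}
\]
On the other hand, $\sum_J\int_{-1}^1|g_{J,\lambda}(y)|^2\,d\lambda$ is $O(r^{2/p})$ and is supported where $|y|\approx2^{-jn_1}$.

Now let $j$ run through a set of $N$ large integers, and take $r=r_j=2^{jn_1}h$, where $h$ is a power of $2$ with all $r_j\le1$. The lower bounds then hold on the common interval $|y|\le ch$, while the supports of the inputs for different $j$ have bounded overlap. Apply \eqref{vv} to Riemann sums in $\lambda$ and pass to the limit. This gives
\begin{equation}\label{Z}
\sum_jZ_j(r_j)^2\lc N^{2/p}.
\end{equation}

Take first $N=1$. Letting $r\to0$ with $j$ fixed, for both choices of $\sigma$, gives $\alpha\le\alpha_d(p)$. Letting $j\to\infty$ with $r=1$ gives $\alpha\le1/n$. So (i) is necessary.

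Finally, suppose that $n>d$ and $\alpha=\alpha_d(p)=1/n$. Then $p>2$, and one of the two choices of $\sigma$ makes $Z_j(r)=1$ for all $j$ and $r$. In that case \eqref{Z} reads $N\lc N^{2/p}$, which is false for large $N$. So (ii) is necessary as well. \qed

\end{document}
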